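# Top-down induction with lookahead: learning smoothed decision trees in almost polynomial time

Claude

*Autonomous unpublished manuscript*

## Abstract

Take any size-$s$ decision tree and any distribution over $\{0,1\}^n$. Flip each input bit with a small constant probability, and negate each subtree with a small constant probability. We determine the complexity of learning the perturbed tree under the perturbed distribution from random examples. For $s,1/\varepsilon\le \mathrm{poly}(n)$:

- *Upper bound:* Time $n^{O(\log\log n)}$ suffices, with polynomial sample and memory complexity. For $\varepsilon\ge 1/\mathrm{polylog}(n)$, a decision tree hypothesis of size $s$ can be found in the same time.
- *Lower bound:* For $\varepsilon=1/n$, every statistical query algorithm has complexity $n^{\Omega(\log\log n)}$.

In particular, under every smooth distribution, almost every labeling of every decision tree is learnable in almost polynomial time. To our knowledge, the best previous bound in this setting was the $n^{O(\log n)}$ of Ehrenfeucht and Haussler (1989). The distribution can be far from product, and we never attempt to learn it. Our algorithm is built on a top-down heuristic that looks $O(\log\log n)$ levels ahead.

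## 1 Introduction

Suppose we receive random examples labeled by an unknown size-$s$ decision tree $f:\{0,1\}^n\to\{\pm1\}$, and wish to find an accurate hypothesis. In practice this is done quickly by top-down heuristics. In theory, the fastest known algorithm takes time $n^{O(\log s)}$ [EH89].

Blanc, Lange, and Tan [BLT20] asked whether top-down heuristics can lead to algorithms with better guarantees. This led to an $n^{O(\log\log n)}$-time algorithm for polynomial-size trees [BLQT21]. That algorithm needs the uniform distribution, and it needs either membership queries or a monotone target.

Some assumption is unavoidable. Parities force statistical query (SQ) algorithms to have complexity $n^{\Omega(\log s)}$ [BFJKMR94]. Under exponential hardness of LWE, no algorithm learns size-$n$ trees under all distributions in time $n^{o(\log n/(\log\log n)^2)}$ [Var26]. These hard instances rely on carefully arranged labels, which makes it natural to study the problem through smoothed analysis [ST04].

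### 1.1 Smooth distributions and smoothed trees

**Definition 1 (Smooth distribution).** Let $\alpha\in(0,\frac12]$. A distribution $\mathcal D$ over $\{0,1\}^n$ is *$\alpha$-smooth* if each coordinate, conditioned on any setting of the others, equals $1$ with probability in $[\alpha,1-\alpha]$.

Drawing from an arbitrary distribution and then flipping each bit independently with probability $\alpha$ gives an $\alpha$-smooth distribution. Irrelevant variables may therefore be strongly correlated with the relevant ones, and there may be dependencies of every order.

**Definition 2 (Smoothed tree).** Let $T$ be a decision tree and $\sigma\in(0,\frac12]$. Give each node $w$ an independent sign $\xi_w$, equal to $-1$ with probability $\sigma$. The *$\sigma$-smoothing* of $T$ multiplies the label of each leaf by the signs on its path, including its own.

For $\sigma=\frac12$ the labels become independent and uniform. The shape of the tree and the variables it queries remain arbitrary. Throughout, $T$ and $\mathcal D$ are chosen adversarially and the signs are drawn afterwards. The learner receives examples $(x,f(x))$, where $x\sim\mathcal D$ and $f$ is the smoothed tree. It knows $s$, $\alpha$, and $\sigma$.

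### 1.2 Bias with lookahead as a splitting criterion

A *restriction* $\pi$ is a consistent set of literals, which we identify with the subcube it defines. Write
$$\mu(\pi)=\mathbb E_{x\sim\mathcal D}[f(x)\mid x\in\pi],$$
and call $|\mu(\pi)|$ the *bias* of $\pi$. Let $\hat\mu$ be the empirical estimate of $\mu$ on a sample. The heuristic we study grows a single branch from the top down. It has a lookahead parameter $h$ and a tolerance $\tau$.

> **Descend**$(\pi)$:
>
> 1. (Look ahead) Among the extensions of $\pi$ by at most $2h$ literals, find one that maximizes $|\hat\mu|$. Replace $\pi$ by it.
> 2. (Test) If $|\hat\mu(\pi)|\ge1-\tau$, return $\pi$ and $\mathrm{sign}(\hat\mu(\pi))$. Otherwise go to Step 1.

*Figure 1: Top-down descent with lookahead.*

### 1.3 This work

We ask the following question.

*Does the quasipolynomial cost of learning decision trees from random examples persist once the tree and the distribution are perturbed?*

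We show that it does not. The exponent drops from $\log n$ to $\log\log n$, and for SQ algorithms it drops no further.

## 2 Our results

Let $n,s\ge2$ and $\varepsilon,\delta\in(0,\frac12)$, and write $N=ns/(\varepsilon\delta)$. We treat $\alpha$ as a constant.

**Theorem 1 (Learning smoothed trees).** *Let $1/\log N\le\sigma\le\frac12$. There is an algorithm with the following guarantee for every size-$s$ tree $T$ and every $\alpha$-smooth $\mathcal D$. Given random examples labeled by the $\sigma$-smoothing of $T$, it outputs a DNF with $O(s\log(1/\varepsilon))$ terms. With probability at least $1-\delta$ over the signs and the examples, this DNF has error at most $\varepsilon$. The running time is*
$$N^{O((\log\log N)/\sigma)},$$
*and the sample and memory complexity are $N^{O(1/\sigma)}$.*

For $N=\mathrm{poly}(n)$ and constant $\sigma$, the time is $n^{O(\log\log n)}$. It remains $n^{o(\log n)}$ whenever $\sigma=\omega(\log\log n/\log n)$.

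We can also learn properly, with no increase in size.

**Theorem 2 (Proper learning).** *In the setting of Theorem 1 with constant $\sigma$, a decision tree of size at most $s$ and error at most $\varepsilon$ can be found with probability at least $1-\delta$. The algorithm uses $\mathrm{poly}(N)$ random examples and time $N^{O(\log((\log N)/\varepsilon))}$.*

The exponent in Theorem 1 is optimal for SQ algorithms, already under the uniform distribution.

**Theorem 3 (Lower bound).** *Fix $\sigma\in(0,\frac12]$. Suppose that for every tree of size at most $n$, algorithm $\mathcal A$ learns its $\sigma$-smoothing under the uniform distribution to error $1/n$ with probability at least $\frac23$.*

*(a) If $\mathcal A$ makes $q$ statistical queries of tolerance $\kappa$, then $q/\kappa^2\ge n^{\Omega(\log\log n)}$.*

*(b) If $\mathcal A$ uses random examples and runs in time $t$, then for some $k=\log\log n-O(1)$, all $k$-juntas on $n-\lfloor\frac12\log n\rfloor$ variables can be learned under the uniform distribution to error $O(n^{-1/2})$ in time $\mathrm{poly}(n,t)$.*

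The fastest known algorithms for $k$-juntas take time $n^{\Omega(k)}$; see [Val15]. So a running time of $n^{o(\log\log n)}$ by any method would be a breakthrough on that problem.

| Reference | Target | Distribution | Access | Time |
|---|---|---|---|---|
| [EH89] | any tree | any | examples | $n^{O(\log n)}$ |
| [BLT20] | any tree | uniform | queries | $n^{O(\log n)}$ |
| [BLQT21] | any tree | uniform | queries | $n^{O(\log\log n)}$ |
| [JS05] | random log-depth tree | uniform | examples | $\mathrm{poly}(n)$ |
| [KST09] | any tree | perturbed product | examples | $\mathrm{poly}(n)$ |
| [AFK13] | any log-depth tree | smooth | local queries | $\mathrm{poly}(n)$ |
| **This work** | any tree, smoothed | smooth | examples | $n^{O(\log\log n)}$ |

*Table 1: Learning polynomial-size decision trees to constant error.*

## 3 Discussion and related work

### 3.1 Why lookahead helps

Under a general smooth distribution, a variable can predict $f$ well without appearing in the tree. Descend may select such variables, and we do not try to prevent this.

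We show instead that it cannot get stuck. In every short restriction, the random signs cause cancellation among the subtrees $2h$ levels down. One of these subtrees must then be much more biased than the restriction itself. Since Descend chooses its restrictions after seeing the labels, we need this for all $n^{O(\log n)}$ short restrictions at once. A lookahead of $O(\log\log n)$ levels exposes enough independent signs for that union bound.

Descend therefore finds a subcube on which $f$ is nearly constant, but we do not control which one. The second step turns this into a learning algorithm. Every leaf of the opposite label must contradict one of the subcube's few literals. This gives a search with logarithmic depth and logarithmic branching.

### 3.2 Related work

Jackson and Servedio [JS05] learn random log-depth trees under the uniform distribution. In their models the queried variables are random as well as the labels.

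Kalai, Samorodnitsky, and Teng [KST09] learn arbitrary trees under randomly perturbed product distributions. Brutzkus, Daniely, and Malach [BDM20] analyze ID3 on juntas in that model. Chandrasekaran and Klivans [CK25] learn juntas under Markov random fields with a perturbed external field. These results allow worst-case labels but use the product or graphical structure of the distribution, so they are incomparable to ours. Awasthi, Feldman, and Kanade [AFK13] handle all smooth distributions, using local membership queries.

Several of our ingredients come from earlier work.

- Lookahead is an old practical heuristic [MS95].
- The signs in Definition 2 form the broadcast process on a tree [EKPS00].
- The use of conflicts between opposite certificates goes back to [BI87].
- The proof of Theorem 2 follows [BLQT21], who restrict the dynamic program of [MR02] to influential variables. We replace their pruning lemma, which is proved for the uniform distribution, by Lemma 7.2.

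### 3.3 Limitations

We do not improve on [EH89] in the worst case. Our perturbation changes a small fraction of the signs in the tree, but it can change the function on about half of the inputs. We do not know whether Theorem 1 holds if only the leaves are perturbed, at a small rate, or if smoothness is dropped. We also leave open whether polynomial time is possible for constant $\varepsilon$.

## 4 Preliminaries

The *size* of a tree is its number of leaves, and no path queries a variable twice. We identify a node with the restriction along its path. Two restrictions *conflict* if one contains the negation of a literal of the other, and are *consistent* otherwise. We write $x^{\oplus i}$ for $x$ with bit $i$ flipped.

Averaging in Definition 1 and applying the chain rule gives the following.

**Fact 4.1.** *If $\pi'$ extends $\pi$ by $k$ literals, then $\alpha^k\le\mathcal D(\pi'\mid\pi)\le(1-\alpha)^k$.*

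Let $v$ be a node of $T$ consistent with $\pi$. Its *free depth* is the number of literals of $v$ outside $\pi$. We call $v$ a *level-$k$ node* for $\pi$ if it has free depth $k$ and its parent queries a variable not fixed by $\pi$. If every leaf consistent with $\pi$ has free depth at least $k\ge 1$, then there are exactly $2^k$ level-$k$ nodes, and they partition $\pi$.

**Parameters.** Set
$$c=\min\{\sigma,\alpha/4\},\qquad d=\lceil\alpha^{-1}\ln(8s/\varepsilon)\rceil,\qquad \tau=\alpha^d/4,$$
$$W=\lceil (A/c)\ln(N/c)\rceil,\qquad \Lambda=W\ln(3n)+\ln(12/\delta),\qquad h=\lceil c^{-1}\ln(8\Lambda)\rceil.$$
Here $A$ is an absolute constant, chosen so that
$$2d+4h+(2/c)\ln(2s)\le W.\tag{1}$$
Such a constant exists because the left side is at most $(4\ln A+O(\ln(N/c)))/c$. When $\sigma\ge1/\log N$, we have
$$d=O(\log N),\qquad W=O((\log N)/\sigma),\qquad h=O((\log\log N)/\sigma).$$

There are at most $(3n)^W$ restrictions with at most $W$ literals. If each of them has a bad event of probability at most $3e^{-\Lambda}$, then with probability at least $1-\delta/4$ none of these events occurs.

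A leaf is *short* if its depth is at most $d$, and *long* otherwise. By Fact 4.1,
$$\Pr_{x\sim\mathcal D}[x\text{ reaches a long leaf}]\le s(1-\alpha)^d\le\varepsilon/8.\tag{2}$$
Since $\alpha\le1-\alpha$, this also gives $\tau\le1/(4s)$.

**Fact 4.2.** *Fix $f$ and draw $m=\lceil8\Lambda\alpha^{-W}\tau^{-2}\rceil=N^{O(1/\sigma)}$ examples. With probability at least $1-\delta/4$, we have $|\hat\mu(\pi)-\mu(\pi)|\le\tau$ for all $|\pi|\le W$.*

*Proof.* Each such $\pi$ has mass at least $\alpha^W$. By a Chernoff bound, it receives at least $m\alpha^W/2$ examples except with probability $e^{-\Lambda}$. Given this, Hoeffding's inequality bounds the probability of an error above $\tau$ by $2e^{-2\Lambda}$. Now take a union bound. ∎

## 5 Analysis of Descend

The analysis has two parts.

- Section 5.1 shows that the bias of every short restriction can be increased substantially by looking ahead.
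- Section 5.2 concludes that Descend halts after adding few literals.

### 5.1 Growth of the bias

Let $B(\pi)$ be the largest bias of an extension of $\pi$ by at most $2h$ literals.

**Lemma 5.1 (Growth lemma).** *With probability at least $1-\delta/4$ over the signs, every $\pi$ with $|\pi|\le W$ satisfies*
$$B(\pi)=1\qquad\text{or}\qquad B(\pi)\ge\max\{1/s,\ 4e^{ch}|\mu(\pi)|\}.$$

*Proof.* Fix $\pi$. It suffices to bound its failure probability by $3e^{-\Lambda}$.

If some leaf consistent with $\pi$ has free depth at most $2h$, then $B(\pi)=1$ for all signs. Assume there is no such leaf. Let $U$ be the set of level-$h$ nodes and $V$ the set of level-$2h$ nodes. For a node $w$, write $p_w=\mathcal D(w\mid\pi)$. Define
$$B^*=\max_{v\in V}|\mu(\pi\cup v)|\le B(\pi).$$

**The bound $1/s$.** For each $v\in V$, choose a leaf $\ell_v$ below $v$ with $\mathcal D(\ell_v\mid\pi\cup v)\ge1/s$. This choice does not depend on the signs. Fix all signs except those of the leaves $\ell_v$.

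Changing $\xi_{\ell_v}$ changes $\mu(\pi\cup v)$ by at least $2/s$. Hence $|\mu(\pi\cup v)|\ge1/s$ with probability at least $\sigma$, independently for the $4^h$ nodes $v$. It follows that
$$\Pr[B^*<1/s]\le e^{-\sigma4^h}\le e^{-\Lambda}.$$
The last step uses $4^h=2^h\cdot2^h\ge h\,e^{ch}\ge\Lambda/\sigma$.

**The bound $4e^{ch}|\mu(\pi)|$.** Start afresh, and fix all signs except those of the nodes at levels $h+1,\dots,2h$. For $v\in V$, let $v_j$ be the level-$j$ node on the path to $v$. Then
$$\mu(\pi\cup v)=a_v\prod_{j=h+1}^{2h}\xi_{v_j},$$
where $a_v$ is determined by the fixed signs. In particular $B^*=\max_v|a_v|$ is now fixed.

We have $\mu(\pi)=\sum_{u\in U}Y_u$, where
$$Y_u=\sum_{v\in V\text{ below }u}p_v\,a_v\prod_{j=h+1}^{2h}\xi_{v_j}.$$
The variables $Y_u$ depend on disjoint sets of signs, so they are independent. They satisfy
$$|Y_u|\le B^*p_u\qquad\text{and}\qquad|\mathbb E\,Y_u|\le(1-2\sigma)^hB^*p_u.$$
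By Fact 4.1, $\sum_up_u^2\le\max_up_u\le(1-\alpha)^h$. Hoeffding's inequality shows that, except with probability $2e^{-\Lambda}$,
$$|\mu(\pi)|\le B^*\Big((1-2\sigma)^h+\sqrt{2\Lambda(1-\alpha)^h}\Big)\le B^*e^{-2ch}\big(1+\sqrt{2\Lambda}\big).$$
Finally, $\Lambda\ge2$ gives $1+\sqrt{2\Lambda}\le2\Lambda\le e^{ch}/4$. Thus $B^*\ge4e^{ch}|\mu(\pi)|$. ∎

### 5.2 Descend finds a certificate

From here until the end of Section 6, we assume the conclusions of Fact 4.2 and Lemma 5.1.

**Definition 3 (Certificate).** For $b\in\{\pm1\}$, a *$b$-certificate* is a restriction that conflicts with every short leaf labeled $-b$.

**Lemma 5.2.** *If $|\pi|\le2d$, then Descend$(\pi)$ returns a pair $(C,b)$ such that $C$ is a $b$-certificate, $C$ extends $\pi$, and $|C|\le W$. It runs in time $(3n)^{2h}\cdot\mathrm{poly}(m,n)$.*

*Proof.* Consider a round that starts at $\rho$ and examines only restrictions with at most $W$ literals. If $B(\rho)=1$, some extension has $|\hat\mu|\ge1-\tau$, and the procedure halts.

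If it does not halt, the second alternative of Lemma 5.1 holds. The chosen extension has bias at least
$$B(\rho)-2\tau\ \ge\ B(\rho)/2\ \ge\ \max\{1/(2s),\ e^{ch}|\mu(\rho)|\}.$$
So if round $j$ does not halt, it ends with bias at least $e^{ch(j-1)}/(2s)$.

Bias is at most $1$, so there are at most $2+\ln(2s)/(ch)$ rounds. Together they add at most $4h+(2/c)\ln(2s)$ literals. By (1) and induction on the round, every restriction examined does have at most $W$ literals. Each round examines at most $(3n)^{2h}$ extensions.

At termination $b\,\mu(C)\ge1-2\tau$, so $\Pr[f(x)=-b\mid x\in C]\le\tau<\alpha^d$. By Fact 4.1, a short leaf consistent with $C$ has probability at least $\alpha^d$ given $C$. It therefore cannot be labeled $-b$. ∎

## 6 From one certificate to a hypothesis: Proof of Theorem 1

The first procedure below obtains a certificate with a requested label. The second uses it to list terms that cover the positive leaves.

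> **Search**$(\pi,b,k)$:
>
> 1. Let $(C,b')=$ Descend$(\pi)$. If $b'=b$, return $C$.
> 2. If $k>0$, call Search$(\pi\cup\{\neg\lambda\},b,k-1)$ for each literal $\lambda\in C\setminus\pi$. If any call returns a certificate, return it.
> 3. Return "None".
>
> **Terms**$(\pi,k)$:
>
> 1. Let $C=$ Search$(\pi,-1,d)$. If $C$ is "None", output $\pi$ and return.
> 2. If $k>0$, call Terms$(\pi\cup\{\neg\lambda\},k-1)$ for each literal $\lambda\in C\setminus\pi$.

*Figure 2: Listing the terms of the hypothesis.*

During Terms$(\varnothing,d)$, every call to Descend has at most $2d$ literals, so Lemma 5.2 applies to it.

**Lemma 6.1 (Correctness of Search).** *Let $|\pi|+k\le2d$. Any restriction returned by Search$(\pi,b,k)$ is a $b$-certificate that extends $\pi$ and has at most $W$ literals. If some short leaf $\ell$ labeled $b$ is consistent with $\pi$ and $|\ell\setminus\pi|\le k$, then Search does not return "None".*

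*Proof.* The first claim follows from Lemma 5.2. For the second, use induction on $k$. If $b'=b$ we are done. Otherwise $C$ is a $(-b)$-certificate, so some $\lambda\in C$ has $\neg\lambda\in\ell$.

Since $\ell$ is consistent with $\pi$, we have $\lambda\notin\pi$. Since $C$ extends $\pi$, we have $\neg\lambda\notin\pi$. Thus $k\ge1$, and the induction hypothesis applies to the call on $\pi\cup\{\neg\lambda\}$. ∎

**Lemma 6.2 (Correctness of Terms).** *Every output of Terms$(\varnothing,d)$ is a $(+1)$-certificate with at most $d$ literals. For every short leaf $\ell$ labeled $+1$, some output consists only of literals of $\ell$.*

*Proof.* A restriction $\pi$ is output only if Search$(\pi,-1,d)$ returns "None". By Lemma 6.1, it then conflicts with every short leaf labeled $-1$.

Now fix $\ell$. Consider a call Terms$(\pi,k)$ in which $\pi$ consists of literals of $\ell$ and $|\ell\setminus\pi|\le k$. The initial call is of this form. If the call does not output $\pi$, it obtains a $(-1)$-certificate $C$ extending $\pi$.

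As in Lemma 6.1, some $\lambda\in C\setminus\pi$ has $\neg\lambda\in\ell\setminus\pi$. So $k\ge1$, and one of the recursive calls has the same form. Since $k$ decreases, some call of this form outputs its restriction. ∎

*Proof of Theorem 1.* Let $F$ be the disjunction of all outputs of Terms$(\varnothing,d)$. By Lemma 6.2, $F$ agrees with $f$ on every short leaf. By (2), its error is at most $\varepsilon/8$.

Both recursions have depth at most $d$ and branching at most $W$. Listing the terms of $F$ therefore takes time
$$O(W^{2d})\cdot(3n)^{2h}\cdot\mathrm{poly}(m,n)=N^{O((\log\log N)/\sigma)}.$$
Only the sample and the recursion stack need to be stored.

It remains to choose a small set of terms, which we do by greedy covering. Let $r=\lceil s\ln(8/\varepsilon)\rceil$, and draw $O((rd\log n+\log(1/\delta))/\varepsilon^2)$ fresh examples. With probability at least $1-\delta/4$, they estimate the following to within $\varepsilon/8$:

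- the mass of the long leaves;
- the error of every DNF with at most $r$ terms of width at most $d$.

Repeat $r$ times: run Terms again, and keep the output that covers the most positive examples not yet covered.

By Lemma 6.2, some $s$ outputs cover the set $P$ of positive examples in short leaves. Each greedy step thus closes at least a $1/s$ fraction of the gap between $|P|$ and the number of positive examples covered so far. In the end at least $(1-\varepsilon/8)|P|$ positive examples are covered. No negative example in a short leaf is covered.

The empirical error is therefore at most $\varepsilon/8$ plus the fraction of examples in long leaves, for a total of at most $3\varepsilon/8$. The true error is at most $\varepsilon/2$. The total failure probability is at most $3\delta/4$, and the sample and memory complexity are $N^{O(1/\sigma)}$. ∎

**Remark 6.3.** The construction of $F$ uses the examples only to estimate $\mu(\pi)=\mathbb E[f\cdot\mathbf 1_\pi]/\mathbb E[\mathbf 1_\pi]$, where the denominator is at least $\alpha^W$. For constant $\sigma$ it is thus an SQ algorithm with tolerance $1/\mathrm{poly}(N)$. Theorem 3(a) applies to it, and by [Kea98] it tolerates random classification noise of any constant rate below $\frac12$.

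## 7 Proper learning: Proof of Theorem 2

Theorem 1 gives a hypothesis that we can evaluate at any point, which lets us estimate influences. For a variable $x_i$ not fixed by $\pi$, define
$$\mathrm{Inf}_i(\pi)=\Pr_{x\sim\mathcal D}[f(x)\ne f(x^{\oplus i})\mid x\in\pi].$$
We show that few variables are influential, and that the variables queried by $T$ are among them except near the leaves.

**Lemma 7.1.** *For every $\pi$, we have $\sum_i\mathrm{Inf}_i(\pi)\le(1+\ln s)/\alpha$, where the sum is over the variables not fixed by $\pi$.*

*Proof.* If $f(x)\ne f(x^{\oplus i})$, then the path of $x$ queries $x_i$. So the sum is at most the expected free depth of the leaf reached. By Fact 4.1 this is at most
$$\sum_{t\ge1}\min\{1,se^{-\alpha t}\}\le\int_0^\infty\min\{1,se^{-\alpha t}\}\,dt=(1+\ln s)/\alpha.\qquad∎$$

Set
$$\theta=\sigma\varepsilon/16\qquad\text{and}\qquad H=\big\lceil\alpha^{-1}\ln\big(4\ln(4s/\delta)/\theta\big)\big\rceil.$$
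Call a node $v$ *bushy* if, conditioned on reaching $v$, an input reaches a leaf more than $H$ levels below $v$ with probability greater than $\varepsilon/4$. This property does not depend on the signs.

**Lemma 7.2.** *With probability at least $1-\delta/4$, every bushy node $v$ queries a variable $x_i$ with $\mathrm{Inf}_i(v)\ge\theta$.*

*Proof.* Fix a bushy $v$ that queries $x_i$. One of its two subtrees contains a set $L$ of leaves, all more than $H$ levels below $v$, with total mass at least $\varepsilon/8$ given $v$. Fix all signs except those of the leaves in $L$. For $\ell\in L$, let
$$Z_\ell=\Pr[x\in\ell\text{ and }f(x)\ne f(x^{\oplus i})\mid x\in v].$$

If $x\in\ell$, then $x^{\oplus i}$ enters the other subtree of $v$, whose labels are fixed. So $Z_\ell$ depends only on $\xi_\ell$, and its two possible values sum to $\mathcal D(\ell\mid v)$.

The $Z_\ell$ are therefore independent and lie in $[0,(1-\alpha)^H]$. Their sum has expectation at least $\sigma\varepsilon/8=2\theta$. Since $\mathrm{Inf}_i(v)\ge\sum_\ell Z_\ell$, a Chernoff bound gives
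$$\Pr[\mathrm{Inf}_i(v)<\theta]\le\exp\Big(-\frac{\theta}{4(1-\alpha)^H}\Big)\le\frac{\delta}{4s}.$$
There are fewer than $s$ internal nodes, and the lemma follows. ∎

*Proof of Theorem 2.*

**Finding candidates.** Apply Theorem 1 with error $\varepsilon_1=\alpha^{d+1}\theta/8=1/\mathrm{poly}(N)$ and failure probability $\delta/4$. Let $G$ be the hypothesis. Smoothness gives $\mathcal D(x^{\oplus i})\le\frac{1-\alpha}{\alpha}\mathcal D(x)$. So for $|\pi|\le d$, replacing $f$ by $G$ changes $\mathrm{Inf}_i(\pi)$ by at most
$$\varepsilon_1\alpha^{-d}\Big(1+\frac{1-\alpha}\alpha\Big)=\theta/8.$$

Using $\mathrm{poly}(N)$ fresh examples, we estimate all these influences of $G$ to within $\theta/8$, with failure probability $\delta/4$. Call $x_i$ a *candidate* for $\pi$ if its estimate is at least $\theta/2$.

Every variable with $\mathrm{Inf}_i(\pi)\ge\theta$ is a candidate, and every candidate has $\mathrm{Inf}_i(\pi)\ge\theta/4$. By Lemma 7.1, each $\pi$ has at most
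$$K=4(1+\ln s)/(\alpha\theta)=O((\log s)/\varepsilon)$$
candidates.

**An accurate admissible tree exists.** Call a tree *admissible* if it has size at most $s$ and consists of two parts:

- a top part of depth at most $d$, in which each node queries one of its candidates;
- an arbitrary tree of depth at most $H$ at each leaf of the top part.

In the smoothed tree, stop each path at its first node that is not bushy or has depth $d$. Keep $H$ further levels below that node, and label any newly created leaves arbitrarily. By Lemma 7.2, the result is admissible.

Inputs that stop at a non-bushy node contribute error at most $\varepsilon/4$. All other inputs reach long leaves. So the error is at most $3\varepsilon/8$.

**Finding such a tree.** Draw $O((s\log n+\log(1/\delta))/\varepsilon^2)$ fresh examples. With probability at least $1-\delta/4$, they estimate the error of every tree of size at most $s$ to within $\varepsilon/4$. An admissible tree of least empirical error then has true error at most $3\varepsilon/8+\varepsilon/2<\varepsilon$.

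We find it by dynamic programming. A state records a path, the point at which its top part ended (if it has), and a size budget. At each state we take the best of three kinds of move: place a leaf, end the top part, or make an allowed query and divide the budget between the two children.

There are at most $\mathrm{poly}(s,d)\cdot(2K+1)^d(2n+1)^H$ states. Together with the call to Theorem 1, the running time is $N^{O(\log((\log N)/\varepsilon))}$. The four failure probabilities sum to $\delta$. ∎

## 8 The lower bound: Proof of Theorem 3

A large smoothed tree contains every small labeling somewhere. We use this to embed a worst-case junta.

**Defining the family of trees.** Let $a=\lfloor\frac12\log n\rfloor$ and $n'=n-a$, and write inputs as $(z,y)\in\{0,1\}^a\times\{0,1\}^{n'}$. Let $k$ be the largest integer with $\sigma^{2^k}\ge n^{-1/4}$, so that $k=\log\log n-O(1)$.

For each $z$, let $S_z$ be an independent uniformly random $k$-tuple of distinct coordinates of $y$. The tree $T_S$ queries all of $z$ and then the variables of $S_z$ in order. All its labels are $+1$. Its size is $2^{a+k}\le n$ for large $n$.

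Its smoothing has the form $f(z,y)=g_z(y_{S_z})$. The truth tables $g_z$ depend only on the signs, which are independent of $S$. Since $\mathcal A$ succeeds for every $T_S$, it succeeds with probability at least $\frac23$ for random $S$.

**Embedding a junta.** Fix $g:\{0,1\}^k\to\{\pm1\}$. Conditioned on the signs of the internal nodes, the events $g_z=g$ are independent, and each has probability at least $\sigma^{2^k}\ge n^{-1/4}$. There are at least $\sqrt n/2$ values of $z$. So with probability $1-o(1)$ there is a first $z^*$ with $g_{z^*}=g$.

The tuple $S_{z^*}$ is uniform, and is independent of the signs and the other tuples. A hypothesis with error $1/n$ has error at most $2^a/n\le n^{-1/2}$ on the subcube $z=z^*$.

*Proof of Theorem 3(a).* Take $g$ to be parity, and write $\chi_S$ for the parity of the coordinates in $S$. We use the standard argument of [BFJKMR94]. Fix the coins of $\mathcal A$, signs for which $z^*$ exists, and all tuples other than $S_{z^*}$.

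On $z=z^*$, a query $\phi(z,y,b)\in[-1,1]$ can be written as $\phi_0(y)+b\,\phi_1(y)$ with $|\phi_1|\le1$. Answer the query as though $\phi_1$ were zero. This answer does not depend on $S_{z^*}$, and it is valid unless $|\mathbb E[\phi_1\chi_{S_{z^*}}]|>\kappa$. By Parseval's identity, that happens for at most $1/\kappa^2$ sets of coordinates.

So for all but $q/\kappa^2$ sets, $\mathcal A$ can be given the same answers and returns the same hypothesis. On $z=z^*$, this hypothesis is $n^{-1/2}$-close to at most one parity. Hence
$$\frac23-o(1)\le\frac{q/\kappa^2+1}{\binom{n'}{k}},$$
which gives $q/\kappa^2\ge n^{\Omega(\log\log n)}$. ∎

*Proof of Theorem 3(b).* Suppose we are given examples of a $k$-junta on $n'$ variables with truth table $g$. Permute the variables at random, so that its relevant tuple is uniform. Draw the signs, and draw the tuples $S_z$ for $z\ne z^*$.

To produce an example for $\mathcal A$, draw $z$ uniformly. Use an example of the junta if $z=z^*$. Otherwise draw $y$ and compute the label directly. Whenever $z^*$ exists, this reproduces the experiment above. With probability at least $\frac23-o(1)$, restricting the output of $\mathcal A$ to $z=z^*$ gives a hypothesis for the junta with error at most $n^{-1/2}$.

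Since $g$ is unknown, we try all $2^{2^k}\le n^{1/4}$ truth tables, stopping each run after time $t$. We then keep the hypothesis that does best on $\mathrm{poly}(n)$ fresh examples. ∎
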